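\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathfrak H}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}

\begin{document}
\title{On base loci of general polarized abelian varieties}
\author{Claude}
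\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(A,L)$ be a general polarized complex abelian variety of type $(d_1,\dots,d_g)$. We prove that $|L|$ is base point free if and only if either $d_1\geq 2$, or $d_g\geq 3$ and $d_1\cdots d_g>g$. For all the other types we compute the dimension of the base locus, and we determine the base scheme whenever $d_1\cdots d_g>g$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An ample line bundle $L$ on a $g$-dimensional abelian variety $A$ has a \textit{type} $\pmb d=(d_1,\dots,d_g)$, a sequence of positive integers each dividing the next. The space $H^0(A,L)$ has dimension
$$
h=d_1\cdots d_g,
$$
and polarized abelian varieties of type $\pmb d$ form an irreducible moduli space. The \textit{base scheme} $\Bs|L|$ is cut out by $h$ ample divisors. Hence it is not empty when $h\leq g$, and a count of equations suggests that, for general $(A,L)$, it should be empty as soon as
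$$
h>g.
$$
The problem of deciding when $|L|$ is base point free originates with Lefschetz, whose theorem says that this is always so if $d_1\geq 2$ (see \cite[Chapter 4]{BL04}). For \textit{primitive} types, those with $d_1=1$, the answer depends on $(A,L)$, and one asks what happens at the general point of the moduli space.

For surfaces the answer is classical (see \cite[Chapter 10]{BL04}), and threefolds were studied in \cite{BLR93}. In arbitrary dimension, Debarre, Hulek and Spandaw proved in \cite{DHS94} that a general polarization of type $(1,\dots,1,d)$ is base point free exactly when $d>g$. The count of equations can however be wrong. Nagaraj and Ramanan showed in \cite{NR95} that a general polarization of type $(1,2,\dots,2)$ has $2^{2g-2}$ base points, although it has $2^{g-1}$ sections.

For an arbitrary type only sufficient conditions seem to be known. By taking products of the varieties of \cite{DHS94} one sees that the general $|L|$ is base point free if
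\begin{equation}\label{eq:sum}
d_1+\dots+d_g\geq 2g
\end{equation}
(see also \cite{FG06}). Lower bounds for Seshadri constants \cite{Ba98} give a condition that involves only $h$, but they require $h$ to be exponential in $g$. Here we solve the problem for every type and in every dimension. It turns out that the count of equations fails only when all sections of $L$ are even.

\begin{Theorem}\label{main_intro}
Let $(A,L)$ be a general polarized abelian variety of type $(d_1,\dots,d_g)$, and set $h=d_1\cdots d_g$.
\begin{itemize}
\item[(\textit{a})] If $h\leq g$, then $\Bs|L|$ has pure dimension $g-h$.
\item[(\textit{b})] If $h>g$ and $d_g\geq 3$, then $|L|$ is base point free.
\item[(\textit{c})] If $h>g$ and $d_g=2$, then $\Bs|L|$ is reduced and consists of
$$
2^{2g-1}-2^{2g-a-1}
$$
points, where $a$ is the number of indices $i$ with $d_i=1$. Up to a translation, these are $2$-torsion points of $A$.
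\item[(\textit{d})] If $h\geq g+2$, then the map defined by $|L|$ is birational onto its image when $d_g\geq 3$, and has degree two when $d_g=2$.
\end{itemize}
\end{Theorem}

For instance, a general polarization of type $(1,\dots,1,3,\dots,3)$, with $b$ entries equal to $3$, is base point free precisely for $g\leq 3^b-1$, while \eqref{eq:sum} covers the range $g\leq 2b$.

The proof is by induction on the number of entries of $\pmb d$ equal to $1$. We let $A$ degenerate to a $\P^1$-bundle over an abelian variety $B$ of dimension $g-1$, with two sections glued after a translation by $v\in B$. These are the rank one degenerations of Mumford \cite{Mu83}, and degenerations of higher rank were used to study linear systems in \cite{DHS94}. Let $\varphi:B\dashrightarrow\P^{h-1}$ be the map given by the polarization of $B$. A base point on the limit comes either from a base point on $B$, or from a solution of
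$$
\varphi(y)=\varphi(y+v).
$$
As $v$ is general, we are led to study the general fiber of $\varphi$.

To do so we compare second order data at two points $x,y$ of such a fiber. A theta function singular at $x$ is also singular at $y$, and there are two ways of relating its Hessians at these points. The chain rule relates them through the differential $J$ of the correspondence $x\mapsto y$. The heat equation, used as in the work of Andreotti and Mayer \cite{AM67}, shows that they are proportional. We prove that these Hessians can be taken to be non-degenerate, by an argument with pencils of quadrics close to those of Ciliberto and van der Geer \cite{CG08}. It follows that $\det J=\pm1$. This forces the correspondence to be \'etale, and then $y=\pm x$.

Section \ref{sec:theta} collects what we need about theta functions and their Hessians. The fibers of $\varphi$ are described in Section \ref{sec:fibers}. Theorem \ref{main_intro} is proved in Section \ref{sec:main}, except for the degeneration step, which is carried out in Section \ref{sec:deg}.

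\medskip

\noindent {\bf Notation and conventions.}
The ground field is $\C$. A property holds for a \textit{general} point of a variety if it holds on a dense Zariski open subset. Vectors are columns, and $\e(x)=\exp(2\pi i x)$. For standard facts on abelian varieties and theta functions we refer to \cite{BL04}.

\section{Theta functions and their Hessians}\label{sec:theta}

This section has two purposes. We exhibit the base points that are forced by symmetry, and we show that, on almost every abelian variety, linear relations among values of theta functions pass to their Hessians.

\begin{Notation}\label{not:theta}
Fix a type $\pmb d=(d_1,\dots,d_g)$, and set $D=\diag(d_1,\dots,d_g)$ and $h=\det D$. Let $\HH_g$ be the Siegel upper half space. For $\tau\in\HH_g$ let $A_\tau=\C^g/(\tau\Z^g+D\Z^g)$. The $h$ functions
$$
\theta_c(\tau,z)=\sum_{m\in\Z^g+c}\e\left(\tfrac12m^T\tau m+m^Tz\right),\qquad c\in D^{-1}\Z^g/\Z^g,
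$$
form a basis of the space of sections of an ample line bundle $L_\tau$ of type $\pmb d$ on $A_\tau$. Up to isomorphism and translation, every pair $(A,L)$ of type $\pmb d$ is of this form. We regard sections of $L_\tau$ as entire functions on $\C^g$, and we often denote a point of $\C^g$ and its class in $A_\tau$ by the same letter.

We write $\theta=(\theta_c)_c$ for the resulting map to $\C^h$, and drop $\tau$ when it is fixed. For $k,l\in\Z^g$ we have
\begin{equation}\label{eq:period}
\theta(z+\tau k+Dl)=\e\left(-\tfrac12k^T\tau k-k^Tz\right)\theta(z),\qquad \theta_c(-z)=\theta_{-c}(z).
\end{equation}
In particular $\Bs|L_\tau|$ is invariant under $z\mapsto -z$. If $S$ is a symmetric $g\times g$ matrix, and $\partial_S$ is the derivative with respect to $\tau$ in the direction $S$, then termwise differentiation gives the \textit{heat equation}
\begin{equation}\label{eq:heat}
4\pi i\,\partial_S\theta_c=\tr(S\Hess\theta_c),
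\end{equation}
where $\Hess$ is the matrix of second derivatives with respect to $z$. A section $f$ is \textit{singular} at $x$ if $f$ and $df$ vanish at $x$.
\end{Notation}

Suppose that $d_g\leq 2$. Then $-c=c$ for every $c$, and so $\theta$ is even. At the point $z=\frac12(\tau k+Dl)$ formula \eqref{eq:period} gives
$$
\theta(z)=\theta(-z+\tau k+Dl)=(-1)^{k^TDl}\,\theta(z).
$$
Thus $z$ is a base point whenever $k^TDl$ is odd.

\begin{Definition}\label{def:expected}
If $d_g\leq 2$, set
$$
\Sigma_\tau=\left\{\tfrac12(\tau k+Dl)\ \big|\ k,l\in\Z^g,\ k^TDl\text{ odd}\right\}\subset A_\tau.
$$
If $d_g\geq 3$, set $\Sigma_\tau=\emptyset$. We say that $L_\tau$ has the \textit{expected base scheme} if either $h\leq g$ and $\dim\Bs|L_\tau|\leq g-h$, or $h>g$ and $\Bs|L_\tau|$ is the reduced scheme $\Sigma_\tau$.
\end{Definition}

If $d_g\leq 2$ and exactly $a$ of the $d_i$ equal $1$, then $k^TDl\equiv k_1l_1+\dots+k_al_a$ modulo $2$. Therefore
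\begin{equation}\label{eq:count}
\#\Sigma_\tau=2^{a-1}(2^a-1)\cdot4^{g-a}=2^{2g-1}-2^{2g-a-1}.
\end{equation}

We come now to Hessians.

\begin{Definition}\label{def:good}
A period matrix $\tau\in\HH_g$ is \textit{good} if $\End(A_\tau)=\Z$ and the following holds for every $r\geq1$. If a section $f$ of $L_\tau$ is singular at $x_1,\dots,x_r\in\C^g$, and $\lambda_1,\dots,\lambda_r\in\C$, then
\begin{equation}\label{eq:good}
\sum_{j=1}^r\lambda_j\theta(x_j)=0\quad\Longrightarrow\quad\sum_{j=1}^r\lambda_j\Hess f(x_j)=0.
\end{equation}
\end{Definition}

\begin{Proposition}\label{prop:good}
Every $\tau\in\HH_g$ outside a set of measure zero is good.
\end{Proposition}

\begin{proof}
It is well known that $\End(A_\tau)=\Z$ outside a countable union of proper analytic subsets of $\HH_g$. For each $r$ consider the analytic set
$$
Z_r=\Big\{(\tau,x_1,\dots,x_r,\lambda_1,\dots,\lambda_r)\ \Big|\ \sum_j\lambda_j\theta(\tau,x_j)=0\Big\}\subset\HH_g\times(\C^g)^r\times\C^r.
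$$
Taking successive singular loci, we write $Z_r$ as a countable union of connected complex manifolds. By Sard's theorem, the critical values of the projections to $\HH_g$ of all these manifolds, for all $r$, form a set of measure zero.

Let $\tau$ be outside this set, and take a point of $Z_r$ over $\tau$. For each symmetric matrix $S$, the manifold through this point has a tangent vector $(S,\dot x_j,\dot\lambda_j)$. Let $f=\sum_ca_c\theta_c$, with constant coefficients $a_c$. The function $\sum_j\lambda_jf(\tau,x_j)$ vanishes on $Z_r$, and differentiating it we obtain
$$
\sum_j\Big(\dot\lambda_jf(x_j)+\lambda_j\,df_{x_j}(\dot x_j)+\lambda_j\,\partial_Sf(x_j)\Big)=0.
$$
If $f$ is singular at all the $x_j$, only the last summands survive. By \eqref{eq:heat}, the symmetric matrix $M=\sum_j\lambda_j\Hess f(x_j)$ then satisfies $\tr(SM)=0$ for every symmetric $S$. So $M=0$.
\end{proof}

\section{Fibers of theta maps}\label{sec:fibers}

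Throughout this section $(A,L)=(A_\tau,L_\tau)$ and $h\geq2$. Let $\varphi:A\dashrightarrow\P^{h-1}$ be the map defined by $\theta$, and let $X\subset\P^{h-1}$ be the closure of its image, a non-degenerate variety. Our goal is to describe the set
$$
R=\left\{(x,y)\in(A\setminus\Bs|L|)^2\ \big|\ \varphi(x)=\varphi(y)\right\}.
$$
We first deal with the effect of isolated base points.

\begin{Lemma}\label{lem:finite}
Assume that $h\geq g+1$, and that $\Bs|L|$ is finite and reduced, possibly empty.
\begin{itemize}
\item[(\textit{a})] All fibers of $\varphi$ have dimension at most one.
\item[(\textit{b})] There is a dense open subset $X^\circ\subset X$ such that $U=\varphi^{-1}(X^\circ)\to X^\circ$ is a finite morphism.
\item[(\textit{c})] If moreover $h\geq g+2$ and $\End(A)=\Z$, then we can arrange that $A\setminus U$ has codimension at least two.
\end{itemize}
\end{Lemma}

\begin{proof}
If there are no base points then $\varphi$ is finite, because $L$ is ample, and we take $U=A$. Suppose that there are base points. Then $g\geq2$, and $d_1=1$ by Lefschetz's theorem.

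The sections of $L$ generate the maximal ideal of each base point $p$. So $\varphi$ extends to a morphism $\widetilde\varphi$ on the blow-up of $A$ at the base points, and $\widetilde\varphi$ maps the exceptional divisor $E_p$ isomorphically onto a linear space $\Lambda_p$ of dimension $g-1$. Let $F$ be a positive dimensional component of a fiber of $\widetilde\varphi$. If $F$ were disjoint from all the $E_p$, then $L$ would be both trivial and ample on $F$. Thus $F$ meets some $E_p$, necessarily in a single point. Hence $\dim F=1$ and $\widetilde\varphi(F)\in\Lambda_p$. This proves (\textit{a}).

Set $X^\circ=X\setminus\bigcup_p\Lambda_p$, which is not empty since $X$ is non-degenerate and $g-1<h-1$. Then $U=\widetilde\varphi^{-1}(X^\circ)$ misses the exceptional divisors, and it is proper and quasi-finite over $X^\circ$. This proves (\textit{b}).

If $\End(A)=\Z$, then the N\'eron-Severi group of $A$ has rank one, and it is generated by $L$ because $d_1=1$. So every divisor in $|L|$ is integral, and two independent sections of $L$ vanish simultaneously only in codimension two. Since $h-g\geq2$ independent sections vanish on $\varphi^{-1}(\Lambda_p)$, we get (\textit{c}).
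\end{proof}

\begin{Corollary}\label{cor:smallh}
If $h\leq g+1$ and $L$ has the expected base scheme, then $\dim R\leq 2g+1-h$.
\end{Corollary}

\begin{proof}
Suppose that $h=g+1$. By Lemma \ref{lem:finite}, the first projection of $R$ has finite fibers over $U$, and fibers of dimension at most one over $A\setminus U$. So $\dim R\leq g$.

Suppose that $h\leq g$. A fiber of $\varphi$ lies in the zero locus of $h-1$ independent sections, and this locus meets a further divisor of $|L|$ in $\Bs|L|$. As $L$ is ample, the fiber has dimension at most $g-h+1$, and the claim follows.
\end{proof}

When $h\geq g+2$ we need much more precise information, and here the Hessians come into play. We use the following classical consequence of projective duality (see \cite{Kl86}). Let $X\subsetneq\P^N$ be an irreducible variety, and let $(p,H)$ be general among the pairs consisting of a smooth point $p\in X$ and a hyperplane $H$ tangent to $X$ at $p$. Let $k$ be the corank of the Hessian at $p$ of a local equation of $H\cap X$ in $X$. Then $H$ is tangent to $X$ along a linear space of dimension $k$ which passes through $p$ and is contained in $X$.

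\begin{Lemma}\label{lem:nondeg}
Assume that $\tau$ is good, that $h\geq g+2$, and that $\varphi$ is generically finite. Then for general $x\in A$ there is a section $f$ of $L$ which is singular at $x$ and satisfies $\det\Hess f(x)\neq0$.
\end{Lemma}

\begin{proof}
Let $(p,H)$ and $k$ be as above, let $f$ be the section defined by $H$, and let $x\in\varphi^{-1}(p)$. Since $p$ is general, $\varphi$ maps a neighborhood of $x$ biholomorphically onto a neighborhood of $p$ in $X$. So $f$ is singular at $x$, and $\Hess f(x)$ has corank $k$. We must show that $k=0$.

Suppose that $k\geq1$. Then $H$ is tangent to $X$ along a line $\ell\subset X$ through $p$. Let $C\subset\C^g$ be a small smooth piece of the curve $\varphi^{-1}(\ell)$ around $x$, and for $y\in C$ let $\xi(y)$ span the tangent line of $C$ at $y$. The section $f$ is singular at every point of $C$, and therefore
$$
\Hess f(y)\,\xi(y)=0\qquad\text{for all }y\in C.
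$$
If $y,y'\in C$ are distinct, their images span $\ell$, so $\theta(x)=\alpha\theta(y)+\beta\theta(y')$ for some $\alpha,\beta\in\C$. By \eqref{eq:good} we have $\Hess f(x)=\alpha\Hess f(y)+\beta\Hess f(y')$. Consequently
$$
\xi(y)^T\,\Hess f(x)\,\xi(y')=0,
$$
and by continuity this holds also for $y=y'$.

The vectors $\xi(y)$ span the tangent space of the abelian subvariety generated by the differences of points of the irreducible algebraic curve containing $C$. Since $\End(A)=\Z$, the variety $A$ is simple, and so they span $\C^g$. Thus $\Hess f(x)=0$, that is, $k=g$. But then $X$ is a linear space of dimension $g<h-1$, which is impossible because $X$ is non-degenerate.
\end{proof}

\begin{Proposition}\label{prop:fibers}
Assume that $\tau$ is good, that $h\geq g+2$, and that $\Bs|L|$ is finite and reduced, possibly empty. Then, outside a subset of dimension at most $g-1$, every point $(x,y)\in R$ satisfies
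$$
y=x\ \text{ if }d_g\geq3,\qquad y=\pm x\ \text{ if }d_g=2.
$$
\end{Proposition}

\begin{proof}
Let $U\to X^\circ$ be as in Lemma \ref{lem:finite}. By parts (\textit{a}) and (\textit{c}) of that lemma, the pairs $(x,y)\in R$ with $x\notin U$ form a set of dimension at most $g-1$. The rest of $R$ is $U\times_{X^\circ}U$, which is finite over $U$. Let $\Gamma$ be the normalization of a $g$-dimensional irreducible component of this fiber product, and let $p_1,p_2:\Gamma\to U$ be the projections. They are finite and surjective.

We claim that the form $\omega=dz_1\wedge\dots\wedge dz_g$ satisfies
\begin{equation}\label{eq:volume}
p_1^*\omega=\pm\, p_2^*\omega.
\end{equation}
Near a general point $(x,y)$, the variety $\Gamma$ is the graph of a local biholomorphism $\psi$ of $\C^g$ with $\psi(x)=y$, and
$$
\theta(z)=\lambda(z)\,\theta(\psi(z))
$$
for a nowhere vanishing holomorphic function $\lambda$. Let $J$ be the Jacobian matrix of $\psi$ at $x$, and let $f$ be a section given by Lemma \ref{lem:nondeg}. Since $f=\lambda\cdot(f\circ\psi)$, the section $f$ is singular at $y$ too, and the chain rule gives
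$$
\Hess f(x)=\lambda(x)\,J^T\Hess f(y)\,J.
$$
On the other hand, \eqref{eq:good} gives
$$
\Hess f(x)=\lambda(x)\Hess f(y).
$$
As $\Hess f(x)$ is invertible, we get $(\det J)^2=1$. This proves \eqref{eq:volume}.

Next we show that $p_1$ is unramified in codimension one. Let $E\subset\Gamma$ be a prime divisor, and let $e_i$ be the ramification index of $p_i$ along $E$. The form $p_i^*\omega$ vanishes to order $e_i-1$ along $E$. So $e_1=e_2$ by \eqref{eq:volume}. The field $\C(\Gamma)$ is the compositum of $K_1=p_1^*\C(A)$ and $K_2=p_2^*\C(A)$ over $\C(X)$. Embed it in a finite Galois extension of $\C(X)$, and let $G_1,G_2$ be the subgroups of the Galois group corresponding to $K_1,K_2$. Then $\C(\Gamma)$ corresponds to $G_1\cap G_2$. Extend the valuation of $E$ to the Galois extension, and let $I$ be its inertia group over $\C(X)$. As the residue characteristic is zero, $I$ is cyclic and
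$$
e_i=[I\cap G_i:I\cap G_1\cap G_2].
$$
Thus $I\cap G_1$ and $I\cap G_2$ are subgroups of the same order of a cyclic group. They coincide, and so $e_1=e_2=1$.

Let $A'\to A$ be the normalization of $A$ in $\C(\Gamma)$ with respect to $p_1$. Since $A\setminus U$ has codimension at least two, this cover is unramified in codimension one. By purity of the branch locus it is \'etale, and hence $A'$ is an abelian variety. The rational map $p_2:A'\dashrightarrow A$ is therefore a homomorphism followed by a translation. It follows that $J=dp_2\circ dp_1^{-1}$ is constant, and represents an element of $\End(A)\otimes\Q=\Q$. Since $\det J=\pm1$, this element is $\pm1$. We conclude that our component is contained in the graph of a map $x\mapsto\pm x+b$, with $b\in A$. This map belongs to the group
$$
G=\{\sigma:A\xrightarrow{\sim}A\ |\ \varphi\circ\sigma=\varphi\}.
$$

It remains to see which of these maps lie in $G$. Denote by $t_b$ the translation by $b$, and let $K(L)=\{b\in A\ |\ t_b^*L\cong L\}\cong(\bigoplus_i\Z/d_i\Z)^2$. Suppose that $t_b\in G$. As $|L|$ has no fixed divisor, $t_b$ preserves every member of $|L|$. So $b\in K(L)$, and a lift of $b$ to the theta group acts on $H^0(A,L)$ as a scalar. The commutator pairing on $K(L)$ is non-degenerate, and therefore $b=0$. Thus $G$ contains no non-trivial translation.

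Suppose now that $\iota:x\mapsto b-x$ lies in $G$. For $k\in K(L)$, the map $\varphi\circ t_k$ differs from $\varphi$ by a projectivity, so $t_k$ normalizes $G$. Hence $t_{2k}=t_k\,\iota\, t_{-k}\,\iota\in G$, and $2k=0$. This shows that $d_g\leq2$. In that case $\theta$ is even, so $x\mapsto -x$ lies in $G$. Then $t_b\in G$, and $b=0$.
\end{proof}

\section{Base loci of general polarized abelian varieties}\label{sec:main}

We are ready to prove our main result. The notation is that of Section \ref{sec:theta}.

\begin{Remark}\label{rem:open}
We always have $\Sigma_\tau\subset\Bs|L_\tau|$. So, when $h>g$, the base scheme is the expected one if and only if it is finite of length at most $\#\Sigma_\tau$, and this number depends only on $\pmb d$. Upper bounds on the dimension and on the length of the base scheme are Zariski open conditions in families, and the moduli space of type $\pmb d$ is irreducible. Therefore, if one $L_\tau$ has the expected base scheme, then so does the general one. In that case, by Proposition \ref{prop:good}, almost every $\tau\in\HH_g$ is good and gives the expected base scheme.
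\end{Remark}

\begin{Theorem}\label{main}
For every type $\pmb d$, the general polarized abelian variety of type $\pmb d$ has the expected base scheme.
\end{Theorem}

\begin{proof}
If $h=1$ the base scheme is the theta divisor, so we assume that $h\geq2$. We argue by induction on the number $a$ of entries of $\pmb d$ equal to $1$. If $a=0$, then $h\geq2^g>g$ and $\Sigma_\tau=\emptyset$, and $|L_\tau|$ is base point free by Lefschetz's theorem.

If $a\geq1$, write $\pmb d=(1,\pmb d')$. By induction and Remark \ref{rem:open}, there is a good $\tau'\in\HH_{g-1}$ for the type $\pmb d'$ such that $L_{\tau'}$ has the expected base scheme. Proposition \ref{prop:deg} below produces from it some $\tau\in\HH_g$ such that $L_\tau$, of type $\pmb d$, has the expected base scheme. We conclude by Remark \ref{rem:open}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_intro}]
When $h\leq g$, the intersection of $h$ ample divisors is not empty, and all its components have dimension at least $g-h$. So (\textit{a}), (\textit{b}) and (\textit{c}) follow from Theorem \ref{main} and \eqref{eq:count}.

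Let $h\geq g+2$. By Theorem \ref{main} and Remark \ref{rem:open}, Proposition \ref{prop:fibers} applies to almost every $\tau$. For these $\tau$, the map $\varphi$ has degree one onto its image if $d_g\geq3$. If $d_g=2$ it has degree two, because $\theta$ is even. Having a given degree is a constructible condition on the moduli space, and (\textit{d}) follows.
\end{proof}

\begin{Corollary}\label{cor:bpf}
A general polarization of type $(d_1,\dots,d_g)$ is base point free if and only if either $d_1\geq2$, or $d_g\geq3$ and $d_1\cdots d_g>g$.
\end{Corollary}

The table below lists, for some primitive types, the largest dimension $g$ covered by \eqref{eq:sum}, and the largest dimension in which the general polarization is in fact base point free.

\medskip

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
$\pmb d$ & condition \eqref{eq:sum} & Corollary \ref{cor:bpf}\\
\hline
$(1,\dots,1,2,4)$ & $4$ & $7$\\
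\hline
$(1,\dots,1,3,3)$ & $4$ & $8$\\
\hline
$(1,\dots,1,4,4)$ & $6$ & $15$\\
\hline
$(1,\dots,1,3,3,3)$ & $6$ & $26$\\
\hline
$(1,\dots,1,2,2,2,4)$ & $6$ & $31$\\
\hline
$(1,\dots,1,5,5,5,5)$ & $16$ & $624$\\
\hline
\end{tabular}
\end{center}

\medskip

\begin{Remark}
The bound $h\geq g+2$ in Theorem \ref{main_intro}(\textit{d}) cannot be lowered: if $h=g+1$ and $d_g\geq3$, then $\varphi$ is a finite cover of $\P^g$ of degree $L^g=(g+1)!$. Neither can one drop the assumption that $(A,L)$ is general. Every primitive type occurs on a product with a principally polarized elliptic curve, and there $|L|$ has a fixed divisor.
\end{Remark}

\begin{Example}
For the type $(1,2,\dots,2)$ with $g\geq3$ we have $a=1$, and Theorem \ref{main_intro}(\textit{c}) gives the $2^{2g-2}$ base points of \cite{NR95}. In dimension $7$ there are three types with $h=8$. The general polarizations of types $(1,1,1,1,1,1,8)$ and $(1,1,1,1,1,2,4)$ define finite covers of $\P^7$, whereas the general polarization of type $(1,1,1,1,2,2,2)$ has exactly $2^{13}-2^9=7680$ base points.
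\end{Example}

\section{Rank one degenerations}\label{sec:deg}

It remains to establish the inductive step used in the proof of Theorem \ref{main}. We work directly with theta series, so that no compactification of the degenerating family is needed.

\begin{Notation}\label{not:deg}
Let $n=g-1\geq1$, and let $\pmb d=(1,\pmb d')$, where $\pmb d'$ is a type of length $n$ with diagonal matrix $D'$. The two types have the same number $h$ of sections. Fix $\tau'\in\HH_n$. Let $B=A_{\tau'}$ be the corresponding variety of type $\pmb d'$, and write $\vartheta:\C^n\to\C^h$ for its vector of theta functions. From now on $\varphi$ and $R\subset B\times B$ refer to $(B,L_{\tau'})$.

For $v\in\C^n$, and $t$ purely imaginary with large imaginary part, set
$$
\tau=\tau(t)=\begin{pmatrix}t&v^T\\ v&\tau'\end{pmatrix}\in\HH_g.
$$
Write $z=(z_0,y)\in\C\times\C^n$, and put
$$
s=\e\left(\tfrac t2+z_0\right),\qquad s'=\e\left(\tfrac t2-z_0\right),
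$$
so that $ss'=\e(t)$. Summing first over the last $n$ indices, we find that $\theta(\tau,z)=\Theta(s,s',y)$, where
$$
\Theta(s,s',y)=\sum_{m\in\Z}s^{m(m+1)/2}\,(s')^{m(m-1)/2}\,\vartheta(y+mv).
$$
By \eqref{eq:period} there is a constant $\kappa$, depending only on $\tau'$ and $v$, such that $\|\vartheta(y+mv)\|=O(\exp(\kappa m^2))$ locally uniformly in $y$. So, for small $\epsilon>0$, the map $\Theta$ is holomorphic on
$$
\Omega=\left\{(s,s',y)\in\C^2\times\C^n\ \big|\ |ss'|<\epsilon\right\},
$$
and
\begin{equation}\label{eq:limit}
\Theta(s,s',y)\equiv\vartheta(y)+s\,\vartheta(y+v)+s'\,\vartheta(y-v)\pmod{ss'}.
\end{equation}
Let $Z\subset\Omega$ be the analytic subspace defined by $\Theta=0$. The hypersurface $\{ss'=\e(t)\}$ of $\Omega$ is an unramified covering of $A_{\tau(t)}$, and its intersection with $Z$ is the inverse image of the scheme $\Bs|L_{\tau(t)}|$.
\end{Notation}

\begin{Lemma}\label{lem:compact}
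Let $t_j\to i\infty$, and let $x_j\in A_{\tau(t_j)}$ be a base point for each $j$. After passing to a subsequence, and possibly replacing every $x_j$ by $-x_j$, the points $x_j$ have representatives in $Z$ converging to a point $(s,0,y)$ such that
\begin{equation}\label{eq:secant}
\vartheta(y)+s\,\vartheta(y+v)=0.
\end{equation}
\end{Lemma}

\begin{proof}
Every point of $A_\tau$ is represented by some $z=\tau\alpha+D\beta$ with $\alpha,\beta\in[-\frac12,\frac12]^g$. Write $\alpha=(\alpha_0,\alpha')$ and $\beta=(\beta_0,\beta')$. Then
$$
y=\alpha_0v+\tau'\alpha'+D'\beta',\qquad \tfrac t2\pm z_0=\left(\tfrac12\pm\alpha_0\right)t\pm\left(v^T\alpha'+\beta_0\right).
$$
So $y$, $s$ and $s'$ are bounded independently of $t$, and a subsequence of the representatives converges to a point of $Z$ with $ss'=0$. The map $z\mapsto-z$ sends $(s,s',y)$ to $(s',s,-y)$, and hence we may assume that $s'=0$ in the limit. Now \eqref{eq:secant} follows from \eqref{eq:limit}.
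\end{proof}

\begin{Proposition}\label{prop:deg}
Assume that $h\geq2$, that $\tau'$ is good, and that $L_{\tau'}$ has the expected base scheme. If the class of $v$ in $B$ is general, and the imaginary part of $t$ is large enough, then $L_{\tau(t)}$ has the expected base scheme.
\end{Proposition}

\begin{proof}
Suppose first that $h\leq g=n+1$. We claim that the solutions $(s,y)$ of \eqref{eq:secant} form a set of dimension at most $g-h$. Write $Y=\Bs|L_{\tau'}|$, so that $\dim Y\leq\max\{0,n-h\}$. There are three kinds of solutions.
\begin{itemize}
\item[--] If $\vartheta(y)\neq0$, then $(y,y+v)\in R$, and $y$ determines $s$. By Corollary \ref{cor:smallh} we have $\dim R\leq2n+1-h$. So the general fiber of the difference map $R\to B$ has dimension at most $n+1-h=g-h$.
\item[--] If $\vartheta(y)=0$ and $s=0$, then $y\in Y$, and $\dim Y\leq g-h$.
\item[--] If $\vartheta(y)=0$ and $s\neq0$, then $y\in Y\cap(Y-v)$. For general $v$ this set is empty or has dimension at most $2\dim Y-n\leq\dim Y-1$. So these solutions form a set of dimension at most $\dim Y\leq g-h$.
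\end{itemize}
This proves the claim, which holds equally with $-v$ in place of $v$. By \eqref{eq:limit}, the fiber over $0$ of the function $ss':Z\to\C$ has dimension at most $g-h$. Suppose that for some sequence $t_j\to i\infty$ there are points $x_j$ at which $\Bs|L_{\tau(t_j)}|$ has dimension greater than $g-h$. Then Lemma \ref{lem:compact} contradicts the upper semicontinuity of the local dimension of the fibers of $ss':Z\to\C$. This settles the case $h\leq g$.

\medskip

From now on suppose that $h>g$, that is, $h\geq n+2$. Then $\Bs|L_{\tau'}|$ is the reduced scheme $\Sigma_{\tau'}$. In particular, at each $p\in\Sigma_{\tau'}$ the $n$ partial derivatives $\partial_i\vartheta(p)$ are linearly independent. A general $v$ has the following properties.
\begin{itemize}
\item[(i)] If $(y,y+v)\in R$, then $d_g=2$ and $2y+v=0$ in $B$.
\item[(ii)] The map $\varphi$ is defined and immersive at every $y\in B$ with $2y+v=0$.
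\item[(iii)] For every $p\in\Sigma_{\tau'}$ we have $\vartheta(p+v)\notin\langle\partial_1\vartheta(p),\dots,\partial_n\vartheta(p)\rangle$.
\end{itemize}
Indeed, (i) follows from Proposition \ref{prop:fibers}, since a subset of $R$ of dimension at most $n-1$ cannot dominate $B$ under the difference map. Property (ii) holds because $\varphi$ is generically finite by Lemma \ref{lem:finite}. Property (iii) holds because the values of $\vartheta$ span $\C^h$ and $n<h$.

If $d_g\geq3$, then $\vartheta$ has no zeros, and by (i) equation \eqref{eq:secant} has no solutions. By Lemma \ref{lem:compact}, $|L_{\tau(t)}|$ is base point free when the imaginary part of $t$ is large.

\medskip

We are left with the case $d_g=2$. Let $P=(s_0,0,y_0)$ be a point of $Z$. We will find a line $\ell\subset\C^2\times\C^n$ through $P$ with the following two properties: its points with $ss'=\e(t)$ represent points of $\Sigma_{\tau(t)}$, and the restriction of $ss'$ to $\ell$ is non-constant and has no critical point with $ss'\neq0$. We will also show that $d\Theta$ has rank at least $n+1$ at $P$.

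This is enough to conclude. Indeed, $\Theta$ vanishes at the points of $\ell$ with $ss'=\e(t)$, hence on $\ell\cap\Omega$. By the rank condition, near $P$ the space $Z$ is a subspace of a smooth curve. So it coincides with the reduced line $\ell$ near $P$. Thus the base points represented by points close to $P$ lie in $\Sigma_{\tau(t)}$, and the base scheme is reduced at them. By Lemma \ref{lem:compact} there can be no sequence of base points $x_j\in A_{\tau(t_j)}$, with $t_j\to i\infty$, each of which is non-reduced or outside $\Sigma_{\tau(t_j)}$.

To find $\ell$, note that for $k=(k_0,k')$ and $l=(l_0,l')$ the point $\frac12(\tau k+Dl)$ has coordinates
\begin{equation}\label{eq:torsion}
z_0=\tfrac12\left(k_0t+v^Tk'+l_0\right),\qquad y=\tfrac12\left(k_0v+\tau'k'+D'l'\right),
\end{equation}
and that it lies in $\Sigma_\tau$ when $k_0l_0+(k')^TD'l'$ is odd.

Assume first that $\vartheta(y_0)=0$. Then $y_0=\frac12(\tau'k'+D'l')$ with $(k')^TD'l'$ odd. By (iii) we have $\vartheta(y_0+v)\neq0$, and so $s_0=0$. Take
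$$
\ell=\left\{y=y_0,\ s=\e(v^Tk')\,s'\right\}.
$$
On $\ell$ the function $ss'$ is a non-zero multiple of $(s')^2$. The two points of $\ell$ with $ss'=\e(t)$ are the points \eqref{eq:torsion} with $k_0=0$ and $l_0\in\{0,1\}$, and they lie in $\Sigma_\tau$. By \eqref{eq:limit}, the derivatives of $\Theta$ at $P$ with respect to $s,y_1,\dots,y_n$ are
$$
\vartheta(y_0+v),\ \partial_1\vartheta(y_0),\ \dots,\ \partial_n\vartheta(y_0),
$$
and they are linearly independent by (iii).

Assume now that $\vartheta(y_0)\neq0$. Then $s_0\neq0$ and $\vartheta(y_0+v)\neq0$, so $(y_0,y_0+v)\in R$. By (i), the vector $\gamma=2y_0+v$ equals $\tau'k'+D'l'$ for some $k',l'\in\Z^n$. Set $k_0=-1$, and choose $l_0$ so that $k_0l_0+(k')^TD'l'$ is odd. The corresponding point \eqref{eq:torsion} lies in $\Sigma_\tau$, and it has $y=y_0$ and $s=s_1$, where $s_1=\e(\frac12(v^Tk'+l_0))$ does not depend on $t$. Take
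$$
\ell=\left\{y=y_0,\ s=s_1\right\},
$$
on which $ss'$ is a coordinate. Letting $t\to i\infty$ we get $\vartheta(y_0)+s_1\vartheta(y_0+v)=0$. Thus $s_1=s_0$, and $P\in\ell$.

Finally we compute the rank at this point. Since $\vartheta$ is even and $\gamma$ is a period, we have $\vartheta(\gamma-y)=u(y)\vartheta(y)$ for a nowhere vanishing holomorphic function $u$. Evaluating this identity and its derivatives at $y=y_0$, where $\gamma-y_0=y_0+v$, we obtain
$$
\vartheta(y_0+v)=u(y_0)\vartheta(y_0),\qquad \partial_i\vartheta(y_0+v)\equiv-u(y_0)\,\partial_i\vartheta(y_0)\pmod{\vartheta(y_0)}.
$$
The first equality and \eqref{eq:secant} give $s_0u(y_0)=-1$. So, by \eqref{eq:limit},
$$
\frac{\partial\Theta}{\partial s}(P)=u(y_0)\vartheta(y_0),\qquad
\frac{\partial\Theta}{\partial y_i}(P)=\partial_i\vartheta(y_0)+s_0\,\partial_i\vartheta(y_0+v)\equiv2\,\partial_i\vartheta(y_0)\pmod{\vartheta(y_0)}.
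$$
By (ii) these $n+1$ vectors are linearly independent, and the proof is complete.
\end{proof}

\begin{thebibliography}{DHS94}

\bibitem[AM67]{AM67} A. Andreotti, A. L. Mayer, \textit{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa (3) 21 (1967), 189--238.

\bibitem[Ba98]{Ba98} Th. Bauer, \textit{Seshadri constants and periods of polarized abelian varieties}, Math. Ann. 312 (1998), 607--623.

\bibitem[BL04]{BL04} Ch. Birkenhake, H. Lange, \textit{Complex abelian varieties}, second edition, Grundlehren Math. Wiss. 302, Springer, 2004.

\bibitem[BLR93]{BLR93} Ch. Birkenhake, H. Lange, S. Ramanan, \textit{Primitive line bundles on abelian threefolds}, Manuscripta Math. 81 (1993), 299--310.

\bibitem[CG08]{CG08} C. Ciliberto, G. van der Geer, \textit{Andreotti-Mayer loci and the Schottky problem}, Doc. Math. 13 (2008), 453--504.

\bibitem[DHS94]{DHS94} O. Debarre, K. Hulek, J. Spandaw, \textit{Very ample linear systems on abelian varieties}, Math. Ann. 300 (1994), 181--202.

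\bibitem[FG06]{FG06} L. Fuentes Garc\'ia, \textit{A note on the global generation of primitive line bundles on abelian varieties}, Geom. Dedicata 117 (2006).

\bibitem[Kl86]{Kl86} S. L. Kleiman, \textit{Tangency and duality}, in Proceedings of the 1984 Vancouver conference in algebraic geometry, CMS Conf. Proc. 6, Amer. Math. Soc., 1986, 163--225.

\bibitem[Mu83]{Mu83} D. Mumford, \textit{On the Kodaira dimension of the Siegel modular variety}, in Algebraic geometry -- open problems (Ravello, 1982), Lecture Notes in Math. 997, Springer, 1983, 348--375.

\bibitem[NR95]{NR95} D. S. Nagaraj, S. Ramanan, \textit{Polarisations of type $(1,2,\dots,2)$ on abelian varieties}, Duke Math. J. 80 (1995), 157--194.

\end{thebibliography}

\end{document}
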